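\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}\def\C{\mathbb C}\def\eps{\varepsilon}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cW{\mathcal W}
\def\fp{\mathfrak p}\def\fn{\mathfrak n}\def\de{\partial}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{deff}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Uniqueness of tangent cones for five-dimensional Einstein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

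\begin{abstract}
We prove that a noncollapsed limit of five-dimensional Einstein manifolds has a unique tangent cone at every point, and that a complete Ricci-flat five-manifold with Euclidean volume growth has a unique tangent cone at infinity. In dimension five, this removes the smoothness assumption on the cross-section from the theorem of Colding and Minicozzi. The main step is a logarithmic gradient inequality for a Weiss-type energy. We obtain it by slicing, and by a Lyapunov--Schmidt reduction of the Einstein--Hilbert functional near an arbitrary tree of Einstein orbifolds, in which the lengths of the necks are among the variables.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to prove the \emph{uniqueness of tangent cones for Einstein spaces of dimension five}, with no assumption on the cone. The proof rests on a gradient inequality that remains valid when the cross-section of the cone is singular. We begin with the terminology.

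Let $(M_i,g_i,p_i)$ be complete $n$-manifolds with
\begin{equation}\label{e:class}
\Ric_{g_i}=\lambda_ig_i,\qquad|\lambda_i|\le1,\qquad\Vol B_1(p_i)\ge v>0 .
\end{equation}
A pointed Gromov--Hausdorff limit $(X,d)$ of such a sequence is a \emph{noncollapsed Einstein limit}. A \emph{tangent cone} at $x\in X$ is a limit of $(X,d/r_j,x)$ with $r_j\to0$. Tangent cones at infinity of a Ricci-flat manifold with Euclidean volume growth are defined with $r_j\to\infty$. By Cheeger and Colding \cite{CC}, each of these is a metric cone $C(Y)$, and the volume of $Y$ does not depend on the sequence $r_j$.

Whether $Y$ itself depends on the sequence is a basic open question of the theory. Under a mere lower bound on the Ricci curvature it can \cite{CC,CoNa}. For Einstein spaces of dimension $n\le4$ it does not \cite{An,BKN}. In higher dimensions, Cheeger and Tian \cite{CT} proved uniqueness for smooth integrable cross-sections, and Colding and Minicozzi \cite{CM} removed the integrability assumption. For singular cross-sections, uniqueness is known for polarized K\"ahler--Einstein limits \cite{DS}, and at $\cH^{n-4}$-almost every point \cite{JN}. As far as we know, no result covers all points in any dimension $n\ge5$. Singular cross-sections already occur for $n=5$, as the product of a line and the Eguchi--Hanson space shows.

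\begin{theo}[Uniqueness at a point]\label{t:1}
A noncollapsed Einstein limit of dimension five has, up to isometry, a unique tangent cone at every point.
\end{theo}

\begin{theo}[Uniqueness at infinity]\label{t:2}
A complete Ricci-flat five-manifold with Euclidean volume growth has, up to isometry, a unique tangent cone at infinity.
\end{theo}

The proof also restricts the possible volumes.

\begin{cor}[Discreteness of volumes]\label{c:vol}
For each $v>0$, only finitely many numbers $V\ge v$ occur as the volume of the cross-section of a cone in Theorem \ref{t:1} or \ref{t:2}, or as the volume of a closed four-manifold with $\Ric=3g$.
\end{cor}

The theorems follow from one inequality. Let $b>0$ be a function on a domain of a five-manifold such that $b^{-3}$ is harmonic. We set $w=|\nabla b|$, $\nu=\nabla b/w$, $B=\Hess b^2-2w^2g$, and
\begin{equation}\label{e:W}
W(t)=e^{-4t}\int_{\{b=e^t\}}\big(6w^4-3w^2B(\nu,\nu)\big).
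\end{equation}
This quantity plays the role of the Weiss energy. If $b$ is the distance from the vertex of $C(Y)$, then $B=0$ and $W=6\Vol(Y)$. We also define $\Theta_m(0)=0$ and
$$
\ell_0(s)=1+\tfrac1s,\qquad\ell_{m+1}=1+\tfrac12\log\ell_m,\qquad\Theta_m(s)=s\,\ell_1(s)\cdots\ell_{m-1}(s)\,\ell_m(s)^2 .
$$
The important property is that $1/\Theta_m$ is integrable at $0$.

\begin{theo}[Logarithmic gradient inequality]\label{t:3}
For every $V>0$ there are $m\ge1$ and $\eps>0$ such that the following holds. Let $(M^5,g)$ be complete, with $\Ric=\lambda g$ and $|\lambda|\le\eps$. Assume that $B_{1/\eps}(p)$ is $\eps$-close, in the pointed Gromov--Hausdorff sense, to a ball about the vertex of a metric cone, and that $|5\Vol B_1(p)-V|\le\eps$. Assume that $b^{-3}$ is harmonic and $|b-d(p,\cdot)|\le\eps$ on $\{\eps<d(p,\cdot)<1/\eps\}$. Then
\begin{equation}\label{e:main}
\Theta_m\Big(\sup_{|t|\le2}|W(t)-6V|\Big)\le\delta,\qquad\text{where}\quad\delta^2=\int_{\{e^{-2}<b<e^2\}}b^{-5}w|B|^2+|\lambda| .
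\end{equation}
\end{theo}

The use of the \L ojasiewicz inequality for uniqueness of blow-ups goes back to Simon \cite{Si}, and its combination with the level sets of the Green function is due to \cite{CM}. Both works need the slices to be smoothly close to a fixed smooth critical point. Here the slices degenerate to a tree of Einstein orbifolds. Such degenerations have been described by Bando \cite{Ba}, Biquard \cite{Bi} and Ozuch \cite{Oz}, and Deruelle and Ozuch \cite{DO} proved a \L ojasiewicz inequality near a single ALE space. In other problems, gradient inequalities near singular objects have been obtained by finding a nonzero leading interaction term \cite{MRS,Sz,Li}. For a general Einstein tree no such term is available.

We use instead a finite-dimensional reduction, as do Engelstein, Spolaor and Velichkov \cite{ESV} for the Alt--Caffarelli functional. They read the monotone energy slice by slice as a functional on the sphere, separate the directions that contribute quadratically, and apply the \L ojasiewicz inequality only to a function of finitely many variables. Our reduction has the neck lengths as additional variables. Einstein metrics do not minimize, so the monotonicity formula takes the place of their competitor.

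\subsection{Sketch of the proof and plan of the paper}
Section \ref{s:prel} collects the preliminaries, and Theorem \ref{t:3} is proved in Section \ref{s:3}. On a well chosen level set, $W$ agrees up to a quadratic error with
$$
\cF(\hat g)=\int(R_{\hat g}-6)\,dV_{\hat g},\qquad\hat g=w^2b^{-2}g ,
$$
and the gradient of $\cF$ at $\hat g$ has size $\delta$. At scales much larger than $\delta$ the slice consists of bodies joined by almost flat necks. The remaining part is so small that it can be replaced by orbifold points. We then correct the slice, at a quadratic cost, so that it belongs to a family $g_{a,T}$, where $a\in\R^n$ and $T$ lists the neck lengths. This family is constructed in Appendix \ref{s:LS}.

The function $\cF(g_{a,T})$ need not be analytic at $T=\infty$. It is, however, a uniform limit of polynomials in $a$, $e^{-cT_i}$ and $T_ie^{-cT_i}$ on a large complex domain. In Appendix \ref{s:A} we prove a gradient inequality for such functions. That proof uses Ilyashenko's quasianalyticity principle \cite{Il}, fields of germs similar to those of \cite{GKS}, and Kurdyka's method \cite{Ku}. Related finiteness theorems appear in the study of limit cycles \cite{KRS,Mo,OA}; we do not use them.

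In Section \ref{s:4} we sum \eqref{e:main} over the scales and deduce Theorems \ref{t:1} and \ref{t:2}.

\section{Notations and preliminary results}\label{s:prel}

\subsection{Notations and known results}
The constants $C,c>0$ may change from line to line, and subsequences are not relabelled. The function $\Theta_m$ is increasing and subadditive, and $\Theta_{m+1}\le\Theta_m$. Moreover
\begin{equation}\label{e:Theta}
\Theta_{m+1}=o(\Theta_m)\ \text{ and }\ \Theta_m(s)=o(\sqrt s)\ \text{ as }s\to0,\qquad\Big(\frac1{\ell_m}\Big)'=\frac{2^{-m}}{(1+s)\Theta_m}.
\end{equation}
We use the following facts about sequences as in \eqref{e:class}.

(F1) \cite{CC,Ch} Volumes of balls converge. If $\lambda_i\to0$ and the volume ratio at a point of the limit does not depend on the radius, then the limit is a cone with that vertex. The Poincar\'e inequality holds with uniform constants. So does the segment inequality $\iint_{B_s\times B_s}\int_{\gamma_{xy}}|f|\le Cs\Vol(B_s)\int_{B_{2s}}|f|$, where $\gamma_{xy}$ is a minimizing geodesic.

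(F2) \cite{CC,Ch,Ho} Locally bounded harmonic functions $u_i$ have locally bounded gradients. They subconverge to a harmonic function $u$, with $|\nabla u_i|\to|\nabla u|$ in $L^2_{loc}$. If $\lambda_i\to0$ and $\big||\nabla u_i|-1\big|+|\Hess u_i|^2\to0$ in $L^1$ of every ball, then the limit splits off a line with coordinate $u$.

(F3) \cite{An,CN} The points with tangent cone $\R^n$ form an open set, on which the convergence is smooth. Its complement has Hausdorff dimension at most $n-4$.

For $n=5$, (F3) shows that in a limit of the form $\R\times C(Z)$ the space $Z$ is a smooth Einstein three-manifold. Hence
\begin{equation}\label{e:flat}
\R\times C(Z)=\R\times\R^4/\Gamma,
\end{equation}
where $\Gamma\subset O(4)$ is finite and acts freely on $S^3$. By a blow-up argument, if $C(Y)$ or $\R\times Y$ is a limit, then the singular points of $Y$ are isolated.

\subsection{The monotonicity formula}
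Let $\Ric=\lambda g$. Since $b^{-3}$ is harmonic, we have $\dv(b^{-4}\nabla b)=0$ and $\Delta b^2=10w^2$. The definition of $B$ and the Bochner formula for $b^2$ give
\begin{equation}\label{e:boch}
B(\nabla b)=b\nabla w^2,\qquad\dv(b^{-6}\nabla w^2)=\tfrac12b^{-8}|B|^2+2\lambda b^{-6}w^2 .
\end{equation}
Thus $W$ is the flux of the $C^1$ field $6w^3b^{-4}\nabla b-2b^{-3}\nabla w^3$, whose divergence is $-2b^3\dv(b^{-6}\nabla w^3)$. For $s<t$ we obtain
\begin{equation}\label{e:mon}
W(s)-W(t)=\int_{\{e^s<b<e^t\}}b^{-5}w\Big(\tfrac32|B|^2+\tfrac32|B(\nu)|^2+6\lambda b^2w^2\Big).
\end{equation}
Also $W=6a-2a'$, where $a(t)=e^{-4t}\int_{\{b=e^t\}}w^4$. Formula \eqref{e:mon} belongs to the family found in \cite{CM2}.

\subsection{Admissible functions}
Let
$$
D_R=\{T\in\C:\re T>R(1+|\im T|)^{1/2}\},\qquad U_{r,R}=\{a\in\C^n:|a_i|<r\}\times D_R^k .
$$
We call $(a,T)=(0,\infty)$ the \emph{corner}, and the sets $U=U_{r,R}$ its neighborhoods. A function on $U$ is \emph{admissible} if, on each $U_{r',R'}$ with $r'<r$ and $R'>R$, it is a uniform limit of real polynomials in $a$, $e^{-T_i}$ and $T_ie^{-T_i}$. These functions form a ring $\cA(U)$, closed under differentiation.

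We use the same definition for functions with values in a complexified Banach space. Admissibility is preserved by uniform limits and by composition with uniformly convergent power series. Hence it is preserved by the contraction principle for analytic maps. The next two lemmas are proved in Appendix \ref{s:A}.

\begin{lemma}[Expansions]\label{l:exp}
Let $f$ be a uniform limit on $D_R$ of polynomials in $e^{-T}$ and $Te^{-T}$. There are polynomials $f_l$ of degree at most $l$, depending linearly and continuously on $f$, such that for all $N\ge1$
$$
\Big|f-\sum_{l<N}f_l(T)e^{-lT}\Big|\le C_N\,e^{-N\re T/4}\sup_{D_R}|f|\qquad\text{on }D_{R'},\quad R'=R'(R).
$$
\end{lemma}

Applied to one variable at a time, this expands an admissible function in any subset of the $T_i$, with coefficients that are admissible in the other variables. In particular an admissible function extends continuously to $T_i=\infty$, and its derivative in $T_i$ is $O(e^{-cT_i})$.

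\begin{lemma}[Finite-dimensional gradient inequality]\label{l:fin}
Let $F$ be admissible, with limit $F_0$ at the corner. There is $m$ such that
$$
\Theta_m(|F-F_0|)\le|\nabla F|
$$
at all real points near the corner, where the gradient is taken in the variables $(a,1/T_1,\dots,1/T_k)$.
\end{lemma}

\subsection{Necks}\label{ss:necks}
A \emph{neck} of outer radius $\rho$ and length $T$ is a set $\{\rho e^{-T}\le|x|\le\rho\}/\Gamma$, with $\Gamma\ne\{1\}$ as in \eqref{e:flat}. We write $r=|x|=\rho e^{-t}$, and $g_E$ for the Euclidean metric. Tensors are represented by their equivariant Cartesian components, which are functions on $[0,T]\times S^3$. We put
$$
\|u\|_{l,\varpi}=\|u/\varpi\|_{H^l([0,T]\times S^3)},\qquad\omega=e^{-t/4}+e^{-(T-t)/4}.
$$
Let $A$ act as multiplication by $\ell$ on spherical harmonics of degree $\ell$. Then $\cL:=r^2\Delta=(\de_t+A)(\de_t-A-2)$ has the right inverse
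\begin{equation}\label{e:P}
P=(2A+2)^{-1}\big[(\de_t-A-2)^{-1}-(\de_t+A)^{-1}\big].
\end{equation}
We use the three weights $\varpi=\omega$, $r\omega$ and $1/r$. The first inverse in \eqref{e:P} is defined by integrating from $t=T$. The second is defined by integrating from $t=0$, with these exceptions:
\begin{itemize}
\item if $\varpi=\omega$, the mode $\ell=0$ is integrated from $T/2$;
\item if $\varpi=r\omega$, the mode $\ell=1$ is integrated from $T/2$ and the mode $\ell=0$ from $T$.
\end{itemize}
After conjugation by the weight, each kernel is bounded by $Ce^{-c(1+\ell)|t-t'|}$. Young's inequality gives, uniformly in $T\ge1$,
\begin{equation}\label{e:Pbound}
\|Pf\|_{l,\varpi}\le C_l\|f\|_{l-2,\varpi}.
\end{equation}
For $\varpi=1/r$ we also have $P\cL u=u$ whenever $u$ vanishes near both ends.

The next lemma is a version, with a Ricci error, of the neck estimates in \cite{BKN,Ba}.

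\begin{lemma}[Coordinates on a neck]\label{l:coord}
Let $\eta$ be small. Let $g$ be a metric on a neck with
$$
r^i|\de^i(g-g_E)|\le\eta\quad(i\le20),\qquad r^{2+i}|\nabla^i\Ric|\le\eta(e^{-t}+e^{t-T})\quad(i\le18).
$$
After removing pieces of bounded length at the ends, there are equivariant harmonic coordinates, with comparable radius function, in which $\|g-g_E\|_{10,\omega}\le C\eta$.
\end{lemma}

\begin{proof}
Let $\tilde\omega=e^{-t/2}+e^{(t-T)/2}$. We claim that $r^2|\Rm|\le C\eta\tilde\omega$. Otherwise there is a sequence of metrics with $\eta\to0$ for which the maximum of $r^2|\Rm|/(\eta\tilde\omega)$ tends to infinity. The distance in $t$ from the maximum point to the ends then tends to infinity. Rescale this point to $|x|=1$ and divide $\Rm$ by its norm there.

Since $\Delta\Rm=\Rm*\Rm+\nabla^2\Ric$, we obtain in the limit a nonzero tensor $K$ on $\R^4\setminus\{0\}$ with harmonic components. It satisfies the second Bianchi identity and $|K|\le|x|^{-3/2}+|x|^{-5/2}$. Hence $K=|x|^{-2}K_0$ with $K_0$ constant. The Bianchi identity gives $x\wedge K_0=0$ for all $x$, so $K_0=0$, a contradiction. By interior estimates the claim extends to $16$ scaled derivatives.

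Consider, in the universal cover, an annulus of fixed length in $t$, scaled to unit size. Normal coordinates on small balls agree up to Euclidean motions and errors $C\eta\tilde\omega$. The annulus is simply connected, so they patch to coordinates $y$, close to $x$, in which $|g-g_E|_{C^{13}}\le C\eta\tilde\omega$. Averaging $\gamma^{-1}y\gamma$ over $\Gamma$ gives equivariant coordinates in which $g$ is equally close to a constant invariant matrix. An equivariant linear change turns this matrix into $g_E$.

Since $\Gamma$ fixes no nonzero vector, the coordinates on consecutive annuli differ, up to $C\eta\tilde\omega$, by an element of $O(4)$ commuting with $\Gamma$. We compose with these elements successively and interpolate. This gives coordinates $x$ with $\|g-g_E\|_{12,\omega}\le C\eta$. Finally, \eqref{e:Pbound} and a Neumann series solve $\Delta_g(x+X)=0$ with $\|X\|_{11,r\omega}\le C\eta$.
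\end{proof}

\section{Proof of Theorem \ref{t:3}}\label{s:3}

We first state a gradient inequality for $\cF$ in dimension four. We deduce Theorem \ref{t:3} from it in Subsections \ref{ss:slice}--\ref{ss:end}, and we prove it in Subsection \ref{ss:prop}.

\subsection{Degenerating sequences and their main property}
Fix a small universal constant $\eps_0$. It is determined by the perturbation arguments on a single neck in Subsection \ref{ss:prop} and Appendix \ref{s:LS}.

\begin{deff}[Degenerating sequence]\label{d:deg}
A sequence $(\Sigma_j,g_j)$ of closed four-orbifolds is \emph{degenerating} if it is covered by bodies and necks, indexed by the vertices and edges of a fixed finite rooted tree, as follows.
\begin{enumerate}
\item The bodies $S_v$ are disjoint fixed compact orbifolds with boundary. There are scales $\rho_{v,j}$, equal to $1$ at the root, such that $\rho_{v,j}^{-2}g_j$ converges smoothly on $S_v$.
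\item The neck from $v$ to a child $v'$ has inner radius $\rho_{v',j}$ and length tending to infinity. Its outer radius is a fixed multiple of $\rho_{v,j}$ and is at most $\eps_0$. Its coordinates are harmonic, and $\|g_j-g_E\|_{10,\omega}\le\eps_0$.
\item Each neck meets its two bodies in collars of unit length, where the rescaled coordinates do not depend on $j$.
\end{enumerate}
\end{deff}

We extend $r$ and $\omega$ smoothly, with $r\simeq\rho_{v,j}$ and $\omega\simeq1$ on $S_v$. The norms then extend to $\Sigma_j$ as
$$
\|u\|_{l,\varpi}^2=\sum_{i\le l}\int\varpi^{-2}r^{2i-4}|\nabla^iu|^2 .
$$
The \emph{defect} of the sequence is $d_j=\|r^2(\Ric_{g_j}-3g_j)\|_{4,1/r}$.

\begin{prop}[Gradient inequality for the slices]\label{p:4d}
Let $(\Sigma_j,g_j)$ be degenerating, with $d_j=o(\min r)$. Along a subsequence, $\cF(g_j)$ has a limit $\cF_\infty$, and $\Theta_m(|\cF(g_j)-\cF_\infty|)\le Cd_j$ for some $m$ and $C$.
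\end{prop}

\subsection{Choice of the slice}\label{ss:slice}
Suppose that Theorem \ref{t:3} fails, and let $(M_j,g_j,p_j,b_j)$ be a counterexample for $m=j$ and $\eps=1/j$. Write $e_j=\sup_{|t|\le2}|W_j-6V|$. Then $\delta_j<\Theta_j(e_j)$, and by increasing $\delta_j$ we may assume $\delta_j>0$. We often omit the index $j$.

The manifolds converge to a cone $C(Y)$ with $\Vol(Y)=V$. By (F2), on compact annuli $w$ is bounded and tends to $1$ in $L^2$. So $W=6a-2a'\to6V$ as distributions, and locally uniformly by \eqref{e:mon}. Thus $e_j\to0$, and \eqref{e:Theta} gives
\begin{equation}\label{e:contra}
\delta_j=o(\Theta_m(e_j))\qquad\text{for every }m .
\end{equation}

We first remove the weight $w$ from \eqref{e:main}. On a small ball of fixed radius, let $\bar w^{3/2}$ be the mean of $w^{3/2}$, so that $\bar w\to1$. Since $|\nabla w|\le C|B|$, the Poincar\'e inequality for $w^{3/2}$ gives $\|w-\bar w\|_{L^2}\le C\delta$. Testing the second identity in \eqref{e:boch} with $\chi^2(\bar w-w)$, for a cut-off $\chi$, we get
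$$
\bar w\int\chi^2|B|^2\le C\int w|B|^2+C\|w-\bar w\|_{L^2}\|\nabla w^2\|_{L^2}+C|\lambda| .
$$
After a covering argument,
\begin{equation}\label{e:B}
\int_{\{1/2<b<2\}}|B|^2\le C\delta^2 .
\end{equation}

On an Einstein manifold the Hessian commutes with the Lichnerowicz Laplacian. By \eqref{e:boch}, $B$ therefore solves a linear system $\Delta B=\Rm*B+\nabla(B*\nabla\log b)$. Let $r_M$ be the harmonic radius, truncated at $1/100$. Interior estimates bound $r_M^{2i}|\nabla^iB|^2(x)$ by the mean of $C|B|^2$ on $B_{r_M/2}(x)$.

By \eqref{e:B}, the coarea formula and the maximal inequality, there is a regular level $\Sigma$ of $b$, with value in $[0.9,1.1]$, that has the following properties. After rescaling $g$ and $b$ so that $\Sigma=\{b=1\}$,
\begin{equation}\label{e:good}
\int_\Sigma\sum_{i\le5}r_M^{2i}|\nabla^iB|^2\le C\delta^2,\qquad\int_{\{|b-1|<s\}}|B|^2\le C\delta^2s\quad\text{for }s<\tfrac14 .
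\end{equation}
In particular $r_M^{1+i}|\nabla^iB|\le C_i\delta/r_M$ on $\Sigma$.

The second fundamental form of $\Sigma$ is $wg+B/(2w)$. The tensor $\Rm(\cdot,\cdot)\nabla b^2$ is the antisymmetrization of $\nabla\Hess b^2$. Hence, where $w\ge1/2$, the Gauss equation and the conformal change $\hat g=w^2g|_\Sigma$ give
\begin{align}
|\Ric_{\hat g}-3\hat g|&\le C(|\nabla B|+|B|+|B|^2+|\lambda|),\label{e:ric}\\
(R_{\hat g}-6)\,dV_{\hat g}&=\big(6w^4-3w^2B(\nu,\nu)-6w\Delta_\Sigma w+O(|B|^2+|\lambda|)\big)\,dV_\Sigma ,\label{e:scal}
\end{align}
together with the differentiated versions of \eqref{e:ric}.

\subsection{Decomposition of the slice}\label{ss:tree}
Let $x_j\in\Sigma_j$ and $\delta_j\ll s_j\ll1$. By \eqref{e:good}, the mean of $s^2|B|^2$ on $B_s(x_j)$ is at most $C\delta^2/s^2$. So the means of $w$ on $B_s(x_j)$ and $B_{2s}(x_j)$ differ by at most $C\delta/s$. Summing over dyadic radii shows that $w\to1$ in mean at scale $s_j$.

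Thus (F2) applies to the harmonic functions $(1-b^{-3})/(3s_j)$. Every limit of $(M_j,s_j^{-2}g_j,x_j)$ is a product $\R\times Y'$, and $s_j^{-2}\hat g_j$ converges smoothly on the regular part of $Y'$.

Let $\theta_j(x,s)$ be the Bishop--Gromov volume ratio of $B_s(x)\subset M_j$. The splitting, (F1), \eqref{e:flat} and a contradiction argument give the following statement.

\smallskip
$(*)$ \emph{Given $\eta>0$ there is $\kappa>0$ with this property for large $j$. If $x\in\Sigma_j$, $\delta_j/\kappa\le s\le\kappa$ and $\theta_j(x,\kappa s)-\theta_j(x,s/\kappa)\le2\kappa$, then $(\Sigma_j\cap\{s/4<d(x,\cdot)<4s\},s^{-2}\hat g_j)$ is $\eta$-close in $C^{25}$ to an annulus in some $\R^4/\Gamma$. There $w\ge1/2$ and $r_M\ge cs$.}
\smallskip

We construct the tree, starting from $Y$ at scale $1$. Let $Y'$ be a limit already constructed, at scale $\rho_j$, and let $q=\lim q_j$ be a singular point of $Y'$ with group $\Gamma$. Fix $\varrho$ so small that $q$ is the only singular point within distance $2\varrho$ and the volume ratio at $(q,\varrho)$ exceeds $|\Gamma|^{-1}-\kappa$. Let $s_j$ be the least radius for which some $x_j\in\Sigma_j\cap\overline B_{\varrho\rho_j}(q_j)$ satisfies
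$$
\theta_j(x_j,s_j)\le|\Gamma|^{-1}+\kappa .
$$
Then $s_j/\rho_j\to0$ and $x_j\to q$. Statement $(*)$ applies at $x_j$ to all radii between $C\max(s_j,\delta_j)$ and $c\rho_j$. As in \cite{AC}, these overlapping annuli patch to a neck on which $\hat g_j$ is $C\eta$-close to $g_E$.

By \eqref{e:ric}, $r^{2+i}|\nabla^i\Ric_{\hat g}|\le C(r^2+\delta/r)$ on this neck. So Lemma \ref{l:coord} applies once the neck is shortened by a fixed amount. For small $\eta$ it gives the coordinates required in Definition \ref{d:deg}.

If $s_j/\delta_j$ stays bounded, we call the neck \emph{terminal}. Otherwise we take a new limit at $(x_j,s_j)$. Its singular set is bounded, hence finite. By the minimality of $s_j$, its groups have order less than $|\Gamma|$. The construction therefore stops after finitely many steps. The bodies are the pieces between the necks, together with collars. The neck coordinates converge on the collars, so we may adjust the identifications to make them independent of $j$ there.

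\subsection{Conclusion of the proof}\label{ss:end}
By \eqref{e:contra} we can choose $\sigma_j\gg\delta_j$ such that $\sigma_j\ll\rho_{v,j}$ for every body and
\begin{equation}\label{e:sigma}
\sigma_j=o(\Theta_m(e_j))\qquad\text{for every }m .
\end{equation}
In a terminal neck the radius $\sigma_j$ is far from both ends, so $\hat g_j-g_E\to0$ at that scale. We cut this tensor off between the radii $\sigma_j$ and $2\sigma_j$. We replace everything inside by a flat ball in $\R^4/\Gamma$, and regard the resulting cap as a new body.

We obtain a degenerating sequence $\tilde g_j$. By \eqref{e:good} and \eqref{e:ric} its defect is at most $C\delta_j+o(\sigma_j)$, so Proposition \ref{p:4d} applies.

Next we compare $\cF(\tilde g_j)$ with the value of $W_j$ at the level $\Sigma_j$. Testing $\dv(b^{-4}\nabla b)=0$ with a cut-off on $\{b<1\}$ gives $\int_{\Sigma\cap B_{C\sigma}(x)}w\le C\sigma^4$. So the removed parts contribute $O(\sigma^4+\sigma^2\delta)$ to \eqref{e:W}. The caps contribute $O(\sigma^2)$ to $\cF$.

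On the rest of $\Sigma$ we use \eqref{e:scal} and integrate $w\Delta_\Sigma w$ by parts. The interior term is $O(\delta^2)$ and the boundary term is $O(\sigma^2)$. By \eqref{e:mon}, the oscillation of $W$ on $[-2,2]$ is $O(\delta^2)$. Hence $\cF_\infty=6V$ and
$$
e_j\le|\cF(\tilde g_j)-\cF_\infty|+C\sigma_j^2 .
$$
Proposition \ref{p:4d} now gives $\Theta_m(e_j)\le C\sigma_j$, which contradicts \eqref{e:sigma}.\qed

\subsection{Proof of Proposition \ref{p:4d}}\label{ss:prop}

\begin{lemma}[Solvability modulo a finite-dimensional space]\label{l:par}
Let $\varpi$ be $r\omega$ or $1/r$. Let $L_j:H^l_\varpi\to H^{l-2}_\varpi$ be second order operators on $\Sigma_j$. Assume that they converge on the rescaled bodies to operators of Laplace type, and that they are $C\eps_0$-close to $\cL$ on the necks. There is a finite-dimensional space $E=\bigoplus E_v$ of smooth tensors, compactly supported in the bodies and independent of $j$ up to scaling, such that
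$$
H^l_\varpi\times E\ni(u,\mu)\mapsto L_ju+\mu
$$
has a uniformly bounded right inverse for large $j$.
\end{lemma}

\begin{proof}
On the necks, $L_j$ has a bounded right inverse by \eqref{e:Pbound}. On the bodies we take the Dirichlet inverse of the limiting rough Laplacian, shifted by a constant. Patching with cut-offs in the collars gives bounded operators $P_j$ with $L_jP_j=I+K_j+o(1)$.

Here $K_jf$ is supported in a fixed compact subset of the bodies and has one more derivative than $f$, with uniform bounds. By Rellich's theorem there is a finite rank operator $\Pi$, acting on each rescaled body separately, with $\|(I-\Pi)K_j\|\le1/4$. Let $E$ be its range. Then $L_jP_j-\Pi K_j$ is uniformly invertible.
\end{proof}

\noindent{\bf Step 1. The gauge.}
Let $\nabla^0$ be a torsion-free connection that is Euclidean on the necks and independent of $j$ on the bodies. Let $Z(g)=\operatorname{tr}_g(\nabla^g-\nabla^0)$ be the DeTurck field. Then $Z(g_j)$ vanishes on the necks, and on the rescaled bodies it converges to a field $Z_\infty$.

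We look for $\varphi=\exp^{\nabla^0}X$ and $Z_j\in Z_\infty+E'$, with $E'$ finite-dimensional, such that the tension field of $\varphi:(\Sigma_j,g_j)\to(\Sigma_j,\nabla^0)$ equals $-Z_j\circ\varphi$. This equation is linear outside the bodies and semilinear on them. At $X=0$, $Z_j=Z_\infty$ its error tends to zero. Lemma \ref{l:par} and the contraction principle give a solution with $\|X\|_{9,r\omega}\to0$ and $Z_j\to Z_\infty$.

The metric $g_j^*=\varphi_*g_j$ satisfies $Z(g^*_j)=Z_j$ and $\|g_j^*-g_j\|_{8,\omega}\to0$. It has the same value of $\cF$ and a comparable defect.

\smallskip
\noindent{\bf Step 2. The correction.}
The operator
$$
\Phi_{Z_j}(g)=\Ric_g-3g-\tfrac12\operatorname{Lie}_{Z(g)-Z_j}g
$$
is elliptic, and $\|r^2\Phi_{Z_j}(g_j^*)\|_{4,1/r}\le Cd_j$. Lemma \ref{l:par} applies to the linearization of $-2r^2\Phi_{Z_j}$, with weight $1/r$. On the ball $\|k\|_{6,1/r}\le Cd_j$, the nonlinear remainder has Lipschitz constant $O(d_j/\min r)=o(1)$. We thus find $g_j'=g_j^*+k_j$ with
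\begin{equation}\label{e:corr}
\Phi_{Z_j}(g_j')=\mu_j\in E,\qquad\|k_j\|_{6,1/r}\le Cd_j,\qquad\|g_j'-g_j\|_{6,\omega}\to0,
\end{equation}
and $\mu_j\to0$ on the rescaled bodies. The last limit in \eqref{e:corr} holds because $(\min r)/r\le C\omega$.

\smallskip
\noindent{\bf Step 3. The reduced function.}
Write $\|k\|^2=\int(|\nabla k|^2+r^{-2}|k|^2)$, so that $\|\cdot\|=\|\cdot\|_{1,1/r}$. The first variation of $\cF$ is
$$
D\cF(g)[k]=-\int\big\langle S-\tfrac12(\operatorname{tr}S)g,\,k\big\rangle,\qquad S=\Ric_g-3g .
$$
Since $|\Rm|\le Cr^{-2}$, the second variation is bounded by $C\|k\|\|k'\|$. Hence
\begin{equation}\label{e:quad}
|\cF(g_j')-\cF(g_j)|\le Cd_j^2,\qquad|D\cF(g_j')[k]|\le Cd_j\|k\| .
\end{equation}

Lemma \ref{l:LS} provides a family $g_\xi$, $\xi=(a,T)$, with $g_j'=g_{\xi_j}$ and $\xi_j$ tending to the corner. The function $F(\xi)=\cF(g_\xi)$ is admissible in $(a,T/8)$. At $\xi_j$, the map $\xi\mapsto g_\xi$ is uniformly Lipschitz from the variables $(a,1/T)$ to the norm $\|\cdot\|$. So \eqref{e:quad} gives $|\nabla F(\xi_j)|\le Cd_j$, and Lemma \ref{l:fin} gives
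$$
\Theta_m(|\cF(g_j')-F_0|)\le Cd_j .
$$
The first bound in \eqref{e:quad} and \eqref{e:Theta} finish the proof.\qed

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:4}

\subsection{Summation over the scales}
Let $V$ be the common volume of the cross-sections. For Theorem \ref{t:2}, let $b^{-3}$ be the Green function with pole $p$. For Theorem \ref{t:1}, choose $p_i\to x$ and let $b_i^{-3}$ be the Dirichlet Green function of a small ball of fixed radius about $p_i\in M_i$. We normalize the flux of $b^{-4}\nabla b$ to be $V$.

By \cite{LY}, $b$ is uniformly comparable to the distance $d$ from the pole, on a smaller ball in the Dirichlet case. Consider any sequence of rescaled manifolds converging to a tangent cone. The limit of $b^{-3}$ is harmonic away from the vertex and comparable to $d^{-3}$. By separation of variables it is a multiple of $d^{-3}$ (see \cite{Di}), and by the normalization it equals $d^{-3}$.

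Thus Theorem \ref{t:3} applies at scale $e^k$ for all large $k$ in the setting of Theorem \ref{t:2}. In the setting of Theorem \ref{t:1}, it applies to $M_i$ at scale $e^k$ for all $k\le-k_0$ and $i\ge i(k)$.

Let $\delta_k$ be the value of $\delta$ at scale $e^k$, and put $E(t)=W(t)-6V-C_0|\lambda|e^{2t}$. If $C_0$ is large, \eqref{e:mon} shows that $E$ is nonincreasing and $\delta_k^2\le C(E(k-2)-E(k+2))$. By \eqref{e:main}, $\Theta_m(|E|)\le C\delta_k$ on $[k-2,k+2]$. Therefore
$$
\delta_k\le C\int_{E(k+2)}^{E(k-2)}\frac{ds}{\Theta_m(|s|)} .
$$
Summing over any interval of scales on which Theorem \ref{t:3} applies, we obtain
\begin{equation}\label{e:sum}
\sum_k\delta_k\le C,
\end{equation}
with $C$ independent of the interval and of $i$.

\subsection{Convergence of the cross-sections}
Let $\psi\in C_c^\infty(0.9,1.1)$ and $d\mu=w^2b^{-5}dV$. Let $\phi$ be a smooth function of the mutual distances of $N$ points that depends only on their truncations at $1/100$. Define
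$$
I(t)=\int\phi\big((e^{-t}d(x_\alpha,x_\beta))_{\alpha<\beta}\big)\prod_{\alpha=1}^N\psi(e^{-t}b(x_\alpha))\,d\mu(x_\alpha).
$$
To estimate $I'(t)$ we rescale to $t=0$. We have $b\psi'(b)\,d\mu=b^{-4}\nabla b\cdot\nabla\psi(b)\,dV$, and $b^{-4}\nabla b$ is divergence free. After an integration by parts, $I'(0)$ is a sum of integrals over pairs $(x,y)$ with $d(x,y)\le1/100$. Each integrand is a bounded multiple of
$$
J=\tfrac12w^2(y)\,\nabla b^2(x)\cdot\nabla_xd+\tfrac12w^2(x)\,\nabla b^2(y)\cdot\nabla_yd-w^2(x)w^2(y)\,d(x,y).
$$
For almost every pair,
$$
\nabla b^2(x)\cdot\nabla_xd+\nabla b^2(y)\cdot\nabla_yd=\int_{\gamma_{xy}}\big(2w^2+B(\dot\gamma,\dot\gamma)\big).
$$
By \eqref{e:boch}, the oscillation of $w^2$ on $\gamma_{xy}$ is at most $C\int_{\gamma_{xy}}|B|$. Hence $|J|\le C\int_{\gamma_{xy}}|B|$. The segment inequality and \eqref{e:B} give $|I'|\le C_{\phi,\psi}(\delta_k+\delta_{k+1})$ on $[k,k+1]$. By \eqref{e:sum}, $I$ has bounded variation.

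In the setting of Theorem \ref{t:2}, $I(t)$ therefore has a limit as $t\to\infty$. In the setting of Theorem \ref{t:1}, the functions $I_i$ subconverge locally uniformly on $(-\infty,-k_0]$ to a function of bounded variation, which has a limit at $-\infty$. In both cases (F1), (F2) and a diagonal argument identify this limit with the corresponding integral on \emph{any} tangent cone $C(Y)$.

We now let $\psi$ concentrate at $1$. For every $N$, the distribution of the truncated distances between $N$ points of $Y$ is then the same for all tangent cones. By Gromov's reconstruction theorem \cite[$3\frac12.5$]{Gr}, these distributions determine a compact metric measure space of full support up to isomorphism. The truncated distance in turn determines the length metric of $Y$. So all tangent cones are isometric.\qed

\subsection{Proof of Corollary \ref{c:vol}}
Fix $V>0$, and let $C(Y)$ be a tangent cone with $\Vol(Y)$ close to $V$. Along manifolds converging to it, $W\to6\Vol(Y)$ and $\delta\to0$. Theorem \ref{t:3} forces $\Vol(Y)=V$. So these volumes, which are bounded above, have no positive accumulation point.

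A sequence of four-manifolds with $\Ric=3g$ and volume at least $v$ has a subsequence that decomposes into bodies and almost flat necks \cite{AC,Ba}, as in Subsection \ref{ss:tree}. By Lemma \ref{l:coord} it is degenerating, with zero defect. Since $\cF=6\Vol$, Proposition \ref{p:4d} shows that the volume is constant along a further subsequence.\qed

\appendix
\section{Proof of Lemmas \ref{l:exp} and \ref{l:fin}}\label{s:A}

The notation in this appendix is independent of the geometry.

\subsection{Proof of Lemma \ref{l:exp}}
For large $C$, the map $T(\xi)=\xi+C\sqrt{1+\xi}$ sends $\{\re\xi\ge0\}$ into $D_R$. Its image contains some $D_{R'}$, on which $\re\xi\ge\frac12\re T$.

On the span of the functions $T^ie^{-lT}$, $i\le l$, let $\pi_N$ be the truncation to $l<N$. If $\pi_Nf=0$, then $f(T(\xi))e^{(N-1/2)\xi}$ is bounded. By the maximum principle,
$$
|f(T(\xi))|\le e^{-(N-1/2)\re\xi}\sup_{D_R}|f| .
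$$
On the real axis $\xi=T-O(\sqrt T)$. So the closure of $\ker\pi_N$ meets the finite-dimensional range of $\pi_N$ only in $0$. Thus $\pi_N$ is bounded, and the estimate passes to uniform limits.\qed

\subsection{Tame fields}
A \emph{standard domain} is a set $\Omega_\varphi=\{\re\zeta>\varphi(|\zeta|)\}$, where $\varphi>0$ is continuous and nondecreasing and $\int^\infty\varphi(r)r^{-2}dr<\infty$. A property holds \emph{eventually} if it holds on some standard domain.

\begin{lemma}[Quasianalyticity]\label{l:PL}
Let $f$ be bounded and holomorphic on $\Omega_\varphi$, and $O(e^{-N\zeta})$ on the real axis for every $N$. Then the germ of $f$ at $+\infty$ vanishes.
\end{lemma}

\begin{proof}
Let $\Psi(\xi)=\xi+\sum_{i\ge0}2\varphi(2^{i+2})\,\xi/(\xi+2^i)$ for $\re\xi>0$. The sum is $o(|\xi|)$ and its terms have positive real part. Also $\re\frac{\xi}{\xi+2^i}\ge\frac12$ when $|\xi|\ge2^i$. So $\Psi$ maps a right half-plane into $\Omega_\varphi$. There $f\circ\Psi$ is bounded and decays superexponentially on the real axis. It vanishes by the Phragm\'en--Lindel\"of theorem.
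\end{proof}

A Hardy field is a field of real germs at $+\infty$ that is closed under differentiation. Its elements are monotone near $+\infty$, and it can be enlarged to contain logarithms \cite{Ro}. We call a real closed Hardy field $\cH\supset\R(\zeta)$ \emph{tame} if each $f\in\cH$ extends holomorphically to a standard domain and:
\begin{itemize}
\item[(T1)] $|f|\le e^{C\re\zeta}$ eventually, for some $C$;
\item[(T2)] if $f\to0$ on the real axis, then $|f|<\eps$ eventually, for each $\eps>0$;
\item[(T3)] if $f\to+\infty$, then some iterated exponential of $f$ exceeds $\zeta$.
\end{itemize}
The algebraic germs form a tame field.

\begin{lemma}[Adding a scale]\label{l:scale}
Let $\cH$ be tame and let $\eta\in\cH$ satisfy $\eta/\zeta\to+\infty$.
\begin{enumerate}
\item[(i)] The inverse function $\zeta(\eta)$ extends holomorphically to a standard domain. It eventually lies in any given standard domain, and $\re\zeta\le\eps\re\eta$ eventually, for each $\eps>0$.
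\item[(ii)] Let $\cH'$ consist of the real germs in $\eta$ that extend holomorphically to a standard domain and have an expansion $\sum f_\nu e^{-\nu\eta}$, with $f_\nu\in\cH$ and real $\nu\to\infty$. This means that, for each $N$, the remainder after the terms with $\nu\le N$ is eventually $O(|e^{-N\eta}|)$. Then $\cH'$ is tame in the variable $\eta$, and its elements are determined by their expansions.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $u=1-d\log\zeta/d\log\eta\in\cH$. On the real axis $0<u<1$ and $\int^\infty u\,d\log\eta=\infty$. So the limit of $d\log u/d\log\eta\in\cH$ is neither positive nor negative. By (T2), this function is smaller than $1/100$ on some $\Omega_\varphi$ inside the given domain.

Continue $\zeta$ along the arc $\eta=re^{i\theta}$, $|\theta|<\pi/2$, by solving $d\log\zeta/d\theta=i(1-u)$. Let $\zeta_0,u_0$ be the values at $\theta=0$. As long as $\zeta\in\Omega_\varphi$ we have $|u/u_0-1|<1/10$. Hence
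$$
\zeta_0/2\le|\zeta|\le2\zeta_0,\qquad\re\zeta\simeq\zeta_0(\cos\theta+u_0).
$$
If $\lim u>0$, then $\zeta$ stays in a closed subsector of the half-plane, and so in $\Omega_\varphi$ for large $r$. If $\lim u=0$, then $\zeta$ stays in $\Omega_\varphi$ when $\re\eta>C\varphi(2\zeta_0)r/\zeta_0$. This condition defines a standard domain, because $r/\zeta_0$ increases and $d\log r\le2\,d\log\zeta_0$.

Finally, $\re\zeta\le C(\zeta_0/r)\re\eta+C\zeta_0u_0$. The function $\zeta_0u_0=-r^2(\zeta_0/r)'$ is monotone and integrable against $r^{-2}dr$. This gives the last claim.

(ii) By (i) and (T1), each nonzero $f\in\cH$ eventually satisfies $|f|^{\pm1}\le e^{\eps\re\eta}$. By Lemma \ref{l:PL}, a nonzero element of $\cH'$ has a leading term. So $\cH'$ is a field. It is closed under differentiation by Cauchy's estimates, and (T1)--(T3) are read off from the leading term.

For the lifting of a simple root, Newton's iteration converges uniformly on one standard domain and gains a fixed power of $e^{-\eta}$ at each step. Its limit therefore lies in $\cH'$. Thus $\cH'$ is henselian, with real closed residue field $\cH$ and value group $\R$. Hence it is real closed.
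\end{proof}

A \emph{tame arc} is a real arc $\gamma=(a,T)$ tending to the corner, with coordinates in a tame field $\cH$, such that each $T_i$ eventually lies in every $D_R$ and $f\circ\gamma\in\cH$ for all $f\in\cA(U)$.

\subsection{Curve selection}
Fix a nonprincipal ultrafilter on the integers. We treat sequences as single numbers or points. Limits, inequalities and the existence of paths are understood along the ultrafilter. A number $z$ is \emph{$\rho$-flat} if $z/\rho^N\to0$ for every $N$.

A \emph{system} consists of functions $h=(h_1,\dots,h_s)$ and $G$ in $\cA(U)$, and of a sequence $p$ tending to the corner in
$$
M=\{x=(a,T)\in U\text{ real}:\ h(x)=0,\ G(x)\ne0\}.
$$
We require that $G$ be divisible by each $e^{-T_i}$ and by an $s\times s$ minor $J$ of $\de h/\de x$. Then $M$ is an analytic manifold. Cramer's rule gives vector fields $D_l$, with coefficients in $\cA(U)$, that annihilate $h$ and span $TM$. We write $D^\alpha$ for their compositions, and $\rho=|G(p)|$.

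\begin{prop}\label{p:curve}
Every system has the following properties.
\begin{enumerate}
\item[(a)] The sequence $p$ lies in one component $M_0$ of $M$, and $M_0$ contains a tame arc $\gamma(\zeta)$. If $\rho\to0$, we can require $|G\circ\gamma|\le e^{-c\zeta}$.
\item[(b)] If $g\in\cA(U)$ and all the $D^\alpha g(p)$, including $g(p)$, are $\rho$-flat, then $g=0$ on $M_0$.
\item[(c)] Let $0<\varpi\to0$, with $\varpi\le e^{-T_i(p)}$ for all $i$. For some constant $K$, $p$ can be joined in $M\cap B_\varpi(p)\cap\{|G|\ge(\rho\varpi)^K\}$ to a point where $|G|\ge\varpi^K$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\rho\not\to0$, then $k=0$ and $G(0)\ne0$. We take the constant arc, and (b) follows from analyticity. So let $\rho\to0$. Call $z$ \emph{small} if $|z|\le\rho^c$ for some constant $c>0$, and \emph{moderate} if $|z|\le\rho^{-c}$ for every $c>0$.

Two positive numbers tending to zero have the same \emph{scale} if neither is flat with respect to the other. Let $\rho_0=\frac12\prod e^{-T_i(p)}$. The \emph{depth} of the system is the number of scales among the nonzero values $|f(p)|$ that are $\rho_0$-flat but not $\rho$-flat, where $f$ ranges over admissible germs at the corner. We argue by induction on $k$ and, for fixed $k$, on the depth. Step 6 shows that the depth is always finite.

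\smallskip
\noindent{\bf Step 1. A simpler system.}
\emph{Case I: some $e^{-T_i(p)}$ is small.} Let $T_1$ be the largest of the $T_i$ at $p$, and $c_i=\lim T_i/T_1$. For $i\ge2$ put $S_i=\pm(T_i-c_iT_1)$, with the sign that makes $S_i(p)\ge0$. We use the coordinates $(a,1/T_1,S)$, and recentre those $S_i$ that are bounded at $p$. This defines a new corner, with neighborhood $\bar U$ and at most $k-1$ unbounded variables.

Put $w=T_1^{-1}\prod e^{-S_i}$ and $\cB=\cA(\bar U)[1/w]$. By Lemma \ref{l:exp}, each $f\in\cA(U)$ has an expansion $\sum f_\nu e^{-\nu T_1}$ with $f_\nu\in\cB$. It is valid where the ratios $|\re S_i|/\re T_1$ are below a fixed constant.

\emph{Case II: no $e^{-T_i(p)}$ is small.} Put $\bar U=U$, $w=\prod e^{-T_i}$ and $\cB=\cA(U)$.

In both cases $w(p)$ is not small, and the elements of $\cB$ are moderate at $p$. Choose $y_1,\dots,y_e\in\cA(\bar U)$ that are small at $p$ and have a Jacobian minor that is not small, with $e$ maximal. This condition is the same in both coordinate systems. Split the original coordinates as $x=(x',x'')$, so that $\Delta=\det\de y/\de x''$ is not small. Newton's method in $x''$ gives a zero $\bar p$ of $y$ with $p-\bar p$ small.

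Choose $\bar G$, not small at $\bar p$ and divisible by $w$ and $\Delta$, so that $(y,\bar G,\bar p)$ is a system. It has smaller $k$ in Case I and smaller depth in Case II. This remains true if we shrink $\bar U$, or multiply $\bar G$ by factors that are not small.

Let $\bar M_0$ be its component. If $f\in\cB$ is small at $p$, then so are all its tangential derivatives, by the maximality of $e$. By (b), $f=0$ on $\bar M_0$. Thus $A=\cB|_{\bar M_0}$ is a domain whose nonzero elements are not small at $\bar p$. Let $K$ be its field of fractions. All elements of $K$ are moderate at $\bar p$.

\smallskip
\noindent{\bf Step 2. Formal expansions.}
We write $x=\bar x+(0,\tau Y)$ with $\bar x\in\bar M_0$. In Case I, $\tau=e^{-cT_1(\bar x)}$. In Case II, $\tau$ is a free parameter, with value $\rho^c$ at $p$. We take $c$ so small that $Y(p)\to0$.

For a subring $A'\subset K$, let $\cR(A')$ be the ring of series $F=\sum F_\nu(Y)\tau^\nu$, with $F_\nu\in A'[Y]$ and real exponents $\nu\to\infty$. We denote truncations by $F_{<N}$. Taylor's formula assigns to each $f\in\cA(U)$ a series $\hat f\in\cR(A)$ such that
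\begin{equation}\label{e:formal}
f(\bar x+(0,\tau Y))=\hat f_{<N}+O\big(|w(\bar x)|^{-C_N}|\tau|^N\big)
\end{equation}
for bounded $Y$, also at complex points. By the chain rule in the variables $(\bar x',Y)$, the derivatives $\de/\de x$ act as derivations of $\cR(A[1/\Delta])$ and of $\cR(K)$. They commute with $f\mapsto\hat f$.

Let $\fp\subset\cR(K)$ consist of the series with $F_{<N}(p)=O(\tau^{N-1})$ for all $N$. A series lies outside $\fp$ exactly when all its long truncations are bounded below at $p$ by one fixed power of $\tau$. So $\fp$ is a prime ideal, and $\hat f\in\fp$ if and only if $f(p)$ is $\rho$-flat.

\smallskip
\noindent{\bf Step 3. A formal relation.}
The ring $\cR(K)$ is a Tate algebra in $Y$ over a complete field of characteristic zero. It is therefore regular and satisfies the Jacobian criterion (see \cite{BGR} and \cite[\S30]{Ma}). That is, if $\fn$ is the maximal ideal of $\cR(K)_\fp$, then an element of $\fn$ whose $Y$-derivatives lie in $\fn$ belongs to $\fn^2$.

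Since $\hat J\notin\fp$, the $\hat h_i$ are independent in $\fn/\fn^2$. By the criterion, some $s\times s$ minor $J'$ of $\de h/\de x''$ is not $\rho$-flat at $p$. The criterion also shows that the $D_l$ separate the cotangent space of the regular local ring $\cR(K)_\fp/(\hat h)$. So each nonzero element of that ring has a derivative $D^\alpha$ that is a unit.

Let $g$ be as in (b), or $g=0$ when we prove (a) and (c). It follows that
\begin{equation}\label{e:rel}
\beta\hat g=\sum q_i\hat h_i,\qquad\beta\notin\fp .
\end{equation}

We claim that $\beta$ and the $q_i$ can be taken in $\cR(A[1/z])$ for a single nonzero $z\in A$. Define the leading monomial of a series to be the lexicographically largest monomial of its first coefficient. By Dickson's lemma, the ideal $I=(\hat g,\hat h)\cR(A)$ has finitely many elements $F^i$ whose leading monomials generate those of all its elements.

Truncate $\beta$ and the $q_i$ at a high order $N$. Let $z$ be the product of $\Delta$, the denominators in these truncations, and the leading coefficients of the $F^i$. The error in the truncated relation lies in $I[1/z]$ and has order at least $N-C$. By cancelling leading terms successively, we write it as a combination of the $F^i$, with coefficients in $\cR(A[1/z])$ of order at least $N-C'$. The process converges, since only finitely many exponents occur below each bound. We obtain a relation \eqref{e:rel} in which $\beta$ has changed only at order $N-C''$. For large $N$ it is still outside $\fp$.

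\smallskip
\noindent{\bf Step 4. A connected family in $M$.}
Choose $L$ such that the long truncations of $\beta$, $\hat J'$ and $\hat G$ exceed $\tau^L$ in absolute value at $p$. Take $N>3L+3$ large. The inequalities
\begin{equation}\label{e:tube}
|Y|<1,\qquad|\hat h_{<N+1}|<\tau^N,\qquad|\beta_{<N}|,\ |\hat J'_{<N}|,\ |\hat G_{<N}|>\tau^L
\end{equation}
hold at $p$. They are semialgebraic conditions on $Y$, on a finite vector $\mathbf c(\bar x)$ of coefficients, and on a finite vector $\boldsymbol\tau$ of powers of $\tau$. By cylindrical decomposition they hold on a cell $\mathcal C$ containing the data of $p$. This cell is a trivial bundle with connected fibres over a cell $\mathcal C'$ in the variables $(\mathbf c,\boldsymbol\tau)$.

Each polynomial that defines $\mathcal C'$ becomes a finite sum $\sum P_\nu\tau^\nu$, with $P_\nu\in A[1/z]$. Multiply $\bar G$ by $z$ and by the numerators of the nonzero $P_\nu$, clearing powers of $w$. Shrink $\bar U$, normalize so that $|\bar G|<1/2$, and let $\bar M_1$ be the new component of $\bar p$. For large $N'$ set
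$$
\cW=\{(\bar x,\tau):\ \bar x\in\bar M_1,\ 0<\tau<|\bar G(\bar x)|^{N'}\},
$$
where $\tau=e^{-cT_1(\bar x)}$ in Case I. This set contains $(\bar p,\tau(p))$. On $\cW$, the first term of each sum dominates and has constant sign. So $(\mathbf c,\boldsymbol\tau)\in\mathcal C'$ on $\cW$.

At the points of $\mathcal C$ over $\cW$, \eqref{e:formal} gives $|h|\le2\tau^N$ and $|J'|,|G|\ge\tau^L/2$. Newton's method in the variables of $J'$ moves each such point by $O(\tau^{N-L})$ to a point of $M$ with $|G|\ge\tau^L/4$. This correction is continuous and fixes $p$. Hence paths in $\cW$ that start at $(\bar p,\tau(p))$ lift to paths in $M$ that start at $p$.

\smallskip
\noindent{\bf Step 5. Proof of (a), (b) and (c).}
In Case II, $\cW$ is connected. Take a tame arc $\bar\gamma(\zeta)$ in $\bar M_1$ and put $\eta=\zeta^2$. By (T1), $(\bar\gamma,e^{-\eta})\in\cW$.

In Case I, apply (c) to $\bar M_1$ with $\varpi=w(\bar p)^2$. Along the resulting path $\tau$ is small and $\bar G$ is not, so the path stays in $\cW$. At its endpoint, $w^K/\bar G\to0$ for some $K$, and $S_i/T_1\to0$.

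Adjoin these quotients as new $a$-variables, with the equations obtained by clearing denominators. This gives a system with fewer than $k$ unbounded variables, whose function $G$ is a power of $\bar G$. In a small neighborhood of its corner, the component of our point projects into $\cW$. By (a), it contains a tame arc $\bar\gamma$ on which
$$
c\zeta\le\log(1/|\bar G|)\le K\log(1/w)=o(T_1).
$$
Let $\eta=-\log\tau$ along $\bar\gamma$. Then $\eta/\zeta\to\infty$.

In both cases we have joined $(\bar p,\tau(p))$ to the arc $(\bar\gamma,e^{-\eta})$ inside $\cW$. Let $\cH'$ be the field of Lemma \ref{l:scale}. Eventually $|w|^{-1}\le e^{\eps\re\eta}$. In Case I we also have $|\re S_i|\le\eps\re\eta$ and $|S_i|\le\eps|\eta|$, so each $T_i$ eventually lies in every $D_R$. By \eqref{e:formal}, $\bar\gamma+(0,e^{-\eta}Y)$ is a tame arc for every bounded $Y\in(\cH')^e$. Expansions along it are obtained by substitution in $\hat f$.

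Since $\cH'$ is real closed, a semialgebraic section of $\mathcal C$ provides such a $Y$. By (T2), the Newton correction converges uniformly on a standard domain, with ratio $O(|e^{-\eta}|)$. We obtain a tame arc $\gamma$ in the component of $p$. Since $G(p)$ is small, $\hat G$ has positive order. This proves (a).

Differentiating \eqref{e:rel} gives $\beta^{|\alpha|+1}D^\alpha\hat g\in(\hat h)$ in $\cR(A[1/z])$. By \eqref{e:tube}, $\beta$ has a nonzero expansion along $\gamma$. So each $D^\alpha g\circ\gamma$ has zero expansion, and vanishes by Lemma \ref{l:scale}. By analyticity $g=0$ on $M_0$. This proves (b).

Statement (c) is trivial if $\varpi$ is small, which is always so in Case I. Otherwise apply (c) to $\bar M_1$ with $\varpi/2$, keeping $\tau=\tau(p)$. At the endpoint, increase $\tau$ to $\varpi^{K'}$ with $K'$ large. This path lies in $\cW$, and its lift proves (c).

\smallskip
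\noindent{\bf Step 6. The depth is finite.}
In Case II we have $s<e$. Indeed, $\fp\cap K[[\tau Y]]$ is a prime ideal that contains $\hat h$ but not $\hat J'$, so its height is at least $s$. It is not maximal, because it omits $\hat G$, which has no constant term.

Suppose that $\rho_0,\dots,\rho_l$ represent the first scales at $p$, with $\rho_l=|f_l(p)|$. Choose a largest family $h^l$ of germs that are $\rho_l$-flat at $p$ and have a Jacobian minor $J_l$ that is not. Let $s_l$ be their number. There is a zero $p'$ of $h^l$ with $|p-p'|\le|h^l(p)|^{1/2}$.

The system $(h^l,J_lf_l\prod e^{-T_i},p')$ has depth $l$. By maximality and (b), every germ $f$ that is $\rho_l$-flat at $p$ vanishes at $p'$. Hence $|f(p)|\le C|h^l(p)|^{1/2}$. So either there is no further scale, or $\rho_{l+1}=\max_i|h^l_i(p)|$ represents the next one. The inequality $s<e$, applied to the system attached to $\rho_{l+1}$, gives $s_{l+1}<s_l$. The process therefore stops.
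\end{proof}

\subsection{Proof of Lemma \ref{l:fin}}
Assume $F_0=0$ and let $Q=|\nabla F|^2$. Both $F$ and $Q$ extend continuously to a compact box $[-r',r']^n\times[R',\infty]^k$. If the lemma fails, there are distinct $t_j\to0$, say positive, and minimum points $p_j$ of $Q$ on $\{F=t_j\}$ with $Q(p_j)<\Theta_j(t_j)^2$.

We may assume that the $p_j$ converge and lie in one open face. We restrict to this face and recentre, so that $p$ tends to a corner. By minimality, $dF\wedge dQ=0$ at $p$. The coefficients of this form are admissible after multiplication by powers of the $e^{-T_i}$.

Choose a largest family $h$ of admissible functions that vanish at $p$ and have independent differentials there, and form a system. If $f(p)=0$, then all $D^\alpha f(p)=0$ by maximality, so $f=0$ on $M_0$ by (b). Since $F$ is not constant on $M_0$, some $D_lF(p)$ is nonzero. We include $F\cdot D_lF$ as a factor of $G$.

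Now $F>0$, $dF\ne0$ and $dF\wedge dQ=0$ on $M_0$. So $Q$ is locally an analytic function of $F$. Analytic continuation along the real line is single valued, hence $Q=q(F)$ on all of $M_0$.

Let $\gamma$ be a tame arc in $M_0$, and put $s=\sum|a_i|+\sum1/T_i$ along it. The coordinates are monotone, so $|dF|\le Cq(F)^{1/2}|ds|$. By (T1) and (T3), $s=o(1/\ell_m(F))$ for some $m$. L'H\^opital's rule in a Hardy field containing $\ell_m(F)$, together with \eqref{e:Theta}, gives $ds/dF=o(1/\Theta_m(F))$. Thus $q(t)\ge\Theta_m(t)^2$ for all small $t>0$. This contradicts the choice of $p_j$.\qed

\section{Lyapunov--Schmidt reduction for $\cF$}\label{s:LS}

Let $g_j'$ be as in \eqref{e:corr}. We shorten the necks by one unit at each end and enlarge the bodies accordingly, so that $Z_j$ and $\mu_j$ vanish on the necks. Let $T=(T_1,\dots,T_k)$ denote the neck lengths.

\begin{lemma}[Lyapunov--Schmidt reduction]\label{l:LS}
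Along a subsequence, there is a family of metrics $g_\xi$, defined for real $\xi=(a,T)$ near the corner, such that:
\begin{enumerate}
\item[(i)] $g_j'=g_{\xi_j}$, where $\xi_j=(a^j,T^j)$ tends to the corner;
\item[(ii)] $\cF(g_\xi)$ is an admissible function of $(a,T/8)$;
\item[(iii)] for $\xi$ near $\xi_j$, after a diffeomorphism, $g_\xi$ is close to $g_{\xi_j}$ in the scaled $C^2$ norm, and
$$
\|g_\xi-g_{\xi_j}\|_{1,1/r}\le C\Big(|a-a^j|+\sum_ie^{-cT^j_i}|T_i-T_i^j|\Big),
$$
with $C$ and $c$ independent of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1. One neck.}
On a neck of outer radius $\rho$, the equation for $g=g_E+h$ is
\begin{equation}\label{e:neck}
\cL h=\mathcal N(h)-6\rho^2e^{-2t}(g_E+h).
\end{equation}
Here $\mathcal N$ is analytic and at least quadratic in $(h,r\de h,r^2\de^2h)$. With the operator $P$ for the weight $\omega$, this is equivalent to
\begin{equation}\label{e:fix}
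h=e^{-tA}\alpha+e^{-(T-t)(A+2)}\beta+e^{-T/8}q+P\big[\mathcal N(h)-6\rho^2e^{-2t}(g_E+h)\big],
\end{equation}
where $\alpha,\beta\in H^{11/2}(S^3)$, $\alpha$ has mean zero, and $q$ is constant. The norm $\|\cdot\|_{6,\omega}$ of the sum of the first three terms is comparable to the norm of the data $z=(\alpha,\beta,q)$. Moreover,
\begin{equation}\label{e:data}
(2A+2)\alpha=-(\de_t-A-2)h|_{t=0}\ \text{ modulo constants},\qquad(2A+2)\beta=(\de_t+A)h|_{t=T}.
\end{equation}
If $z$ and $\rho$ are at most $C\eps_0$, then \eqref{e:fix} has a unique small solution $h(z,\rho^2,T)$, given by Picard iteration.

The same iteration works for complex data and for $T/8\in D_R$. We use the contour $t(x)=x+i\chi(x/\re T)\im T$, $0\le x\le\re T$. Here $\chi$ is smooth, equals $0$ on $[0,\frac13]$ and $1$ on $[\frac23,1]$, and $\chi(\frac12)=\frac12$. The norms are computed with the measure $dx$, the derivative $\de_t=t'(x)^{-1}\de_x$, and real parts in $\omega$.

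The kernels in \eqref{e:P} have the same modulus as before. Since $|\im T|\le C(\re T)^2$, the linear estimate and the Sobolev product estimates lose only powers of $\re T$, and only in the middle third. The right-hand side of \eqref{e:neck} gains a factor $\omega$, which absorbs these powers.

\smallskip
\noindent{\bf Step 2. Admissibility.}
Let $z$ and $\rho^2$ be admissible functions. We claim that the restrictions of $h$ to the two collars, and the integral of $R-6$ over the neck, are admissible. By uniform approximation we may assume that $z$, $\rho^2$ and the nonlinearities are polynomials, that $z$ involves finitely many spherical harmonics, and that $h$ is a Picard iterate.

Put $s=T-t$. Let $\mathcal P_i$ be the span of the functions $t^us^ve^{-(lt+ns)/4}$ with
$$
2l,2n\in\mathbb N,\qquad l-n\in\mathbb Z,\qquad u\le2l,\qquad v\le2n,\qquad u+v\le l+n-i .
$$
The first three terms of \eqref{e:fix} have coefficients in $\mathcal P_1$. Also $e^{-2t}\in\mathcal P_2$ and $\mathcal P_1\mathcal P_1\subset\mathcal P_2$, and $\de_t$ preserves each $\mathcal P_i$.

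Each integration in $P$ maps $\mathcal P_2$ to $\mathcal P_1$. Consider first $\int_0^te^{-\ell(t-t')}\cdots dt'$ with $\ell\ge1$. If $l-n\ne4\ell$, the upper endpoint raises no degree. The lower endpoint gives terms $T^{v'}e^{-\ell t-nT/4}$ with $v'\le2n$, and these lie in $\mathcal P_1$. If $l-n=4\ell$, the degree in $s$ does not grow, and the total degree becomes at most $l+n-1\le2l$.

Integration from $T$ is symmetric. Integration from $T/2$ produces, besides terms with the original exponents and no larger degrees, only multiples of $e^{-(l+n)T/8}$ by polynomials of degree at most $l+n-1$.

So all iterates have coefficients in $\mathcal P_1$. For fixed $t$, or fixed $s$, an element of $\mathcal P_1$ is a polynomial in $e^{-T/8}$ and $Te^{-T/8}$. The integrand of $\cF$ carries a factor $e^{-2t}$, so it lies in $\mathcal P_2$, and we integrate it from $T/2$ to each end. This proves the claim.

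\smallskip
\noindent{\bf Step 3. Matching.}
Let $u$ consist of the rescaled metrics $g_S\in H^6$ on the bodies, the data $z$ of the necks, and the finite-dimensional variables $Z$ and $\mu$. Define
$$
\cG(u,T)=\big(\Phi_Z(g_S)-\mu,\ (g_S-g_E-h)|_{\rm collars}\big)\in H^4\times H^6 ,
$$
where $\Phi_Z$ is written in the rescaled metrics. The scales are constant multiples of products of the $e^{-T_i}$. So $\cG$ is analytic in $u$, and it preserves admissibility by Step 2.

The metrics $g_j'$ give zeros $(u_j,T^j)$ of $\cG$. By \eqref{e:corr} and \eqref{e:data}, $u_j$ converges to some $u_\infty$ along a subsequence. By Lemma \ref{l:exp} and Cauchy's estimates, $\cG$ and $D_u\cG$ converge uniformly near $u_\infty$ as $T\to\infty$. Let $L=D_u\cG(u_\infty,\infty)$.

Up to compact terms, $\|L\dot u\|$ controls $\|\dot u\|$. Indeed, interior estimates control $\dot g_S$ away from the boundaries of the bodies, and hence $\dot h$ near the ends of the necks. Then \eqref{e:data} controls $\dot\alpha$ and $\dot\beta$. These control $\dot h$, and therefore $\dot g_S$, on the whole collars.

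So $L$ has a finite-dimensional kernel and closed range. Let $\Pi_0$ and $\Pi_1$ be the orthogonal projections onto them. The contraction principle solves
$$
\Pi_1\cG(u,T)=0,\qquad\Pi_0(u-u_\infty)=a
$$
uniquely near $u_\infty$, and the solution $u(a,T)$ is admissible. We define $g_\xi$ by interpolating between $g_S$ and $g_E+h$ on the collars, with a fixed cut-off. Then (i) follows from uniqueness and (ii) from Step 2.

\smallskip
\noindent{\bf Step 4. The Lipschitz bound.}
Let $D$ be the expression in parentheses in (iii). By Lemma \ref{l:exp}, the rescaled metrics on the bodies and collars differ by $O(D)$. On the $i$-th neck, let $f$ be the difference of the two solutions of \eqref{e:neck} at equal values of $t$. In $H^2$, $f$ is $O(D)$ near the outer end and $O(D+|T_i-T^j_i|)$ near the inner end, where $r\le Ce^{-T_i}$. Moreover,
$$
|\cL f|\le C\eps_0(|f|+|r\de f|+|r^2\de^2f|)+CDe^{-2t}.
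$$
We cut $f$ off near the ends, and use $P\cL=I$ and \eqref{e:Pbound} with weight $1/r$. This gives $\|f\|_{2,1/r}\le CD$.

It remains to account for the change of $T_i$ itself. We absorb the change of length by a diffeomorphism of the inner collar, and everything beyond that collar is rescaled. Both operations change the metric by a relative amount $O(|T_i-T_i^j|)$, on a region where $\int r^{-2}dV\le Ce^{-2T_i}$. This proves (iii).
\end{proof}

\end{document}
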